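\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,mathrsfs}
\usepackage{hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\title{Nonlinear stability of periodic and almost periodic solutions of the defocusing NLS equation under localized perturbations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the stability of non-decaying solutions of the defocusing cubic nonlinear Schr\"odinger equation on the line. We prove that every finite-gap solution, and in particular every periodic travelling wave, is stable for all time under small perturbations in $L^2(\R)$, up to a modulation of its phases. The estimate is linear in the size of the perturbation. The proof has a parallel in the comparison of Whitham's averaged Lagrangian with the linear theory in \cite{CM2020}. We use a linearized problem to extend the action off the wave, so that the difference between a Lagrangian and its average becomes a positive conserved density. We then pass to infinitely many gaps. Every smooth reflectionless solution with finite total gap length, and hence every smooth spatially periodic solution, is shown to be stable under small perturbations in $W^{2,1}(\R)$: on each window of fixed length, the perturbed solution stays uniformly close to the isospectral set.
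\end{abstract}

\section{Introduction}

This paper concerns the stability of non-decaying solutions of the defocusing nonlinear Schr\"odinger equation
\begin{equation}\label{eq:nls}
i\psi_t=\psi_{xx}-\tfrac12|\psi|^2\psi,\qquad x\in\R,
\end{equation}
under localized perturbations. The factor $\frac12$ is a normalization. The solutions in question are the periodic travelling waves, their multiphase (finite-gap) generalizations \cite{IK1976,Previato1985,GeHo2003}, and solutions with infinitely many phases, such as a generic spatially periodic solution \cite{GK2014}.

The stability of the travelling waves is well understood when the perturbation is itself periodic. Gallay and H\u{a}r\u{a}gu\c{s} proved orbital stability for perturbations with the period and Floquet multiplier of the wave \cite{GH2007}. Bottman, Deconinck and Nivala proved spectral stability, and used a higher conserved quantity to treat perturbations whose period is a multiple of that of the wave \cite{BDN2011}; see also Gallay and Pelinovsky \cite{GP2015}. The admissible size of the perturbation in such arguments shrinks as the multiple grows, so they say nothing about localized perturbations.

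For localized perturbations, the second variation of a conserved quantity has continuous spectrum touching the origin, and finitely many constraints cannot make it coercive. Until recently only plane waves could be handled, since they reduce to constants \cite{Zhidkov2001}. For these, Koch and Liao constructed conserved energies down to the level of $L^2$ \cite{KL2023}. The first result for waves that do not reduce to constants is due to Bukieda and de Rijk \cite{BR2026}, who proved that cnoidal waves of the Korteweg--de Vries equation are stable in $H^2(\R)$ up to a phase modulation. Their framework uses Floquet--Bloch theory and a one-parameter symmetry group. They leave open the periodic waves of \eqref{eq:nls}, where two modulation functions interact. Long-time asymptotics on a finite-genus background have been obtained by steepest descent \cite{FLYZ2026}, but this is different from a bound, uniform in time, in terms of the size of the perturbation.

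A related work is that of Clarke and Marangell \cite{CM2020} on equations of NLS type. Following Whitham \cite{Whi1999}, they apply a Legendre transform and write the averaged Lagrangian as wavenumber times action, minus a Hamiltonian. They then match the derivatives of the action with the structure of the linearized operator along the symmetry directions \cite{LBJM2019}. The outcome is that hyperbolicity of the modulation equations is necessary for spectral stability. We also relate an action to a linearized problem, in our case to prove stability. We choose a Lagrangian which is also a conserved density of \eqref{eq:nls}, and let its linearized equations dictate how the action is extended away from the wave. The Lagrangian then exceeds its Whitham average, up to an exact derivative, by a quantity comparable at every point to the squared distance from the wave. Neither slow variation nor periodicity is needed.

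The first main result, Theorem~\ref{th:one}, applies to every $n$-phase solution $\Phi(\theta_*+kx+\omega t)$. If the initial datum is perturbed by a small $v_0\in L^2(\R)$, then there are phases $\theta(x,t)\in\R^n$ such that
\[
\sup_{t\in\R}\Big(\|\psi(t)-\Phi(\theta(t))\|_{L^2}+\|\theta_x(t)-k\|_{L^2}\Big)\le C\|v_0\|_{L^2}.
\]
The case $n=2$ settles the problem left open in \cite{BR2026} (Corollary~\ref{cor:tw}). For larger $n$ the waves are in general only quasi-periodic in $x$, and there is no Bloch decomposition. The second main result, Theorem~\ref{th:two}, removes the restriction to finitely many phases. It covers every smooth periodic solution, and smooth reflectionless solutions with Cantor spectrum of finite total gap length. Its proof keeps the Weyl functions used for Theorem~\ref{th:one} but replaces the Lagrangian by a trace formula. It requires more decay of the perturbation and gives no rate. To our knowledge, no stability result under localized perturbations was available for \eqref{eq:nls} beyond plane waves.

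Several ingredients come from elsewhere. Combinations of conserved quantities were used for periodic finite-genus KdV waves in \cite{ND2010}. Conservation laws at low regularity built from the Lax operator are those of \cite{KVZ2018,KT2018}. The square-summed distance to an isospectral torus appears in \cite{DKS2010}. Our finite-dimensional Hamiltonian system is of the type studied in \cite{AHP1988}, and our positive density is a strict Hamilton--Jacobi subsolution in the sense of weak KAM theory \cite{Bernard2007}. In Section~\ref{sec:inf} we use trace formulas in the manner of \cite{Craig1989,GS1996,CG2002}, and the invariance of generalized reflection coefficients under integrable flows \cite{Rybkin2008,Remling2015}.

Section~\ref{sec:lin} describes the waves and solves the linear problem. Section~\ref{sec:whi} constructs the positive density and proves Theorem~\ref{th:one}. Section~\ref{sec:inf} proves Theorem~\ref{th:two}, and Section~\ref{sec:dis} discusses what remains open. Routine calculations are collected in the appendices.

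\section{Finite-gap waves and the linear theory}\label{sec:lin}

In this section we realize the finite-gap waves as an invariant torus of a Hamiltonian system in the variable $x$, and study the linearization of that system about the torus.

\subsection{The Lax pair}

We write vectors in $\C^3$ as $m=(a,b,\tilde b)$ and put $m^*=(\bar a,\overline{\tilde b},\bar b)$. We call $m$ \emph{real} if $m=m^*$, and then omit its third entry. A polynomial vector is real if it is real for real $\lambda$. For $Y=(\alpha,\beta,\tilde\beta)$, set
\begin{gather*}
\ip Ym=\alpha a-\tfrac12(\beta\tilde b+\tilde\beta b),\qquad
\hat Y=\frac i2\begin{pmatrix}\alpha&-\beta\\ \tilde\beta&-\alpha\end{pmatrix},\\
Y\times m=\Big(\tfrac1{2i}(\beta\tilde b-\tilde\beta b),\ i(\alpha b-\beta a),\ -i(\alpha\tilde b-\tilde\beta a)\Big).
\end{gather*}
The map $Y\mapsto\hat Y$ takes $\times$ to the commutator and real vectors to $\mathfrak{su}(1,1)$. The bilinear form is invariant, and has signature $(+,-,-)$ on real vectors. In particular, a non-zero real vector orthogonal to a timelike one has negative square. With the real polynomial vectors
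\[
U=(\lambda,i\psi),\qquad V=(\lambda^2+\tfrac12|\psi|^2,\ i\lambda\psi+\psi_x),
\]
equation \eqref{eq:nls} is equivalent to $U_t-V_x+U\times V=0$.

If $u'=\hat Yu$, then $f=u_1/u_2$ solves the Riccati equation
\[
f'=\rho_Y(f):=i\alpha f-\tfrac i2(\beta+\tilde\beta f^2).
\]
Thus $\rho_U(f)=i\lambda f+\frac12(\psi-\bar\psi f^2)$. The system $u_x=\hat Uu$ is the eigenvalue equation of the self-adjoint Dirac operator
\[
\mathcal D_\psi=\begin{pmatrix}-2i\partial_x&i\psi\\-i\bar\psi&2i\partial_x\end{pmatrix}.
\]
For $\psi\in L^1_{\rm loc}$ and $\Im\lambda>0$ it has solutions $u^\pm$, unique up to scalars, which are square integrable at $\pm\infty$. The \emph{Weyl functions} $f=u_1^-/u_2^-$ and $g=u_2^+/u_1^+$ are analytic in $\lambda$ and have modulus less than one \cite{CG2002}.

\begin{lemma}\label{lem:weyl}
\textup{(a)} Suppose that $\int_I|\psi|\le K_0$ for all unit intervals $I$, and that $\Im\lambda\ge K_0+1$. If $|\tilde f|\le1$ and $\tilde f_x=\rho_U(\tilde f)+w$ on $\R$, then
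\[
|f(x)-\tilde f(x)|\le e^{K_0}\int_{-\infty}^xe^{-(x-s)}|w(s)|\,ds .
\]
The corresponding estimate holds for $g$ with the direction of $x$ reversed.

\textup{(b)} Let $\psi$ be a smooth solution of \eqref{eq:nls} with bounded derivatives on a time strip, and let $T_t=\hat VT$ with $T|_{t=0}=I$. Then the spectrum of $\mathcal D_{\psi(t)}$ is independent of $t$, and $f$ and $1/g$ evolve by the M\"obius action of $T$. In particular, $f_t=\rho_V(f)$.
\end{lemma}

\begin{proof}
(a) The bounded function $\delta=\tilde f-f$ solves $\delta_x=(i\lambda-\frac12\bar\psi(f+\tilde f))\delta+w$. The integral from $s$ to $x$ of the real part of the coefficient is at most $K_0-(x-s)$.

(b) The zero curvature equation gives $\partial_x-\hat U(t)=T(\partial_x-\hat U(0))T^{-1}$, and $T$, $T^{-1}$, $T_x$ are bounded in $x$. So $T$ preserves both invertibility from $H^1$ to $L^2$ and square integrability of solutions at $\pm\infty$.
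\end{proof}

\subsection{The isospectral torus}

Fix $n\ge1$ and real numbers $E_1<\dots<E_{2n}$, and let $R(\lambda)=\prod_i(\lambda-E_i)$. The \emph{gaps} are the intervals $(E_{2j-1},E_{2j})$, and the \emph{bands} are the components of $\{\lambda\in\R:R(\lambda)>0\}$. For large $|\lambda|$ let $y=\sqrt R=\lambda^n+\cdots$. We write $(\cdot)_+$ for the polynomial part of an expansion at infinity, and $[\,\cdot\,]_{-1}$ for the coefficient of $\lambda^{-1}$.

\begin{definition}\label{def:torus}
The isospectral torus $\mathcal T$ is the set of real polynomial vectors $M=(A,B)$ such that $A$ is monic of degree $n$, $\deg B\le n-1$, $\ip MM=R$, and $A$ has opposite signs on the two bands adjacent to each gap.
\end{definition}

The following description is classical \cite{IK1976,Previato1985,GeHo2003}. We prove it in Appendix~\ref{app:torus}.

\begin{lemma}\label{lem:torus}
The set $\mathcal T$ is a compact connected manifold of dimension $n$. Its tangent space at $M$ consists of the real polynomial vectors $Z_0$ of degree at most $n-1$ with $\ip M{Z_0}\equiv0$. The vector fields
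\[
X_lM=Y_l\times M,\qquad Y_l=(\lambda^{l-1}M/y)_+,\qquad l\ge1,
\]
are tangent to $\mathcal T$ and commute, and $X_1,\dots,X_n$ are everywhere independent.
\end{lemma}

There are therefore angles $\theta\in\T^n=\R^n/2\pi\mathbb Z^n$ on $\mathcal T$ in which every $X_l$ is constant. We write $X_2=k\cdot\nabla_\theta$ and $X_3=\omega\cdot\nabla_\theta$, and define $\Phi(\theta)$ by $B=i\Phi\lambda^{n-1}+\cdots$. Then $Y_2=U$ with $\psi=\Phi$. Writing $\partial_x$ for $X_2$, the equations $M_x=U\times M$ and $\ip MM=R$ give
\begin{equation}\label{eq:expand}
\frac My=(1,0)+\frac{(0,i\Phi)}\lambda+\frac{(\frac12|\Phi|^2,\Phi_x)}{\lambda^2}
+\frac{\big(\Im(\bar\Phi\Phi_x),\,-i(\Phi_{xx}-\frac12|\Phi|^2\Phi)\big)}{\lambda^3}+\cdots .
\end{equation}
Moreover, $X_l\Phi$ is the second entry of the coefficient of $\lambda^{-l}$ in \eqref{eq:expand}. Hence $X_1\Phi=i\Phi$, $Y_3=V$, and $\Phi(\theta_*+kx+\omega t)$ solves \eqref{eq:nls} for every $\theta_*$. These are the \emph{$n$-gap solutions}. Until the end of Section~\ref{sec:whi}, constants depend only on $\mathcal T$.

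\subsection{A Lagrangian and its linearized equations}

Choose a point $q_j$ in each gap. Choose distinct $z_1,\dots,z_n$ with $\Im z_j\ge\max|\Phi|+2$, so large that $A+y\neq0$ and $|B/(A+y)|\le\frac12$ at each $z_j$ on all of $\mathcal T$. Put
\[
Q=\prod_j(\lambda-q_j),\qquad P=\prod_j(\lambda-z_j)(\lambda-\bar z_j),\qquad c_j=\frac{2iQ(z_j)y(z_j)}{P'(z_j)} .
\]
Until the end of Section~\ref{sec:whi}, $f=(f_1,\dots,f_n)\in\C^n$ stands for the values of the Weyl function at $z_1,\dots,z_n$. It satisfies $f_x=F(f,\psi)$, where $F_j=\rho_{U(z_j)}(f_j)$. Our Lagrangian is
\begin{equation}\label{eq:L}
L(f,\psi)=\tfrac12|\psi|^2+\Re\sum_jc_j\bar\psi f_j .
\end{equation}
We shall see that $L$ is a conserved density of \eqref{eq:nls}.

To make the Legendre transform, introduce momenta $p\in\C^n$, the pairing $p\cdot w=\Re\sum_jp_jw_j$, and the vectors
\[
m_j=(p_jf_j+c_j,\ p_jf_j^2+2c_jf_j,\ p_j).
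\]
This is a chart on the quadric $\ip{m_j}{m_j}=c_j^2$. It covers the points where $a+c_j\ne0$, and there $f_j=b/(a+c_j)$. Note that $\partial m_j/\partial p_j=(f_j,f_j^2,1)$ is null. For fixed $Y$,
\begin{equation}\label{eq:ham}
i\ip Y{m_j}=p_j\rho_Y(f_j)+ic_j(\alpha-\tilde\beta f_j),
\end{equation}
and Hamilton's equations for \eqref{eq:ham} in the variables $(f_j,p_j)$ are $m_j'=Y\times m_j$. Completing the square in $\psi$, we have
\begin{equation}\label{eq:legendre}
p\cdot F(f,\psi)-L(f,\psi)=H(f,p)-\tfrac12|\psi-\psi_*(f,p)|^2,\qquad
\psi_*=\tfrac12\sum_j\big(\overline{\tilde b_j}-b_j\big),
\end{equation}
which defines the Hamiltonian $H$. By \eqref{eq:ham} with $Y=U(z_j)$, its flow is $m_{j,x}=U(z_j)\times m_j$ with $\psi=\psi_*$. The symplectic form is $\Omega(\delta,\delta')=\delta p\cdot\delta'f-\delta'p\cdot\delta f$.

We encode a point of phase space by the real polynomial vector
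\[
N=P(\lambda)\bigg[(1,0)+\frac1{2i}\sum_j\Big(\frac{m_j}{\lambda-z_j}-\frac{m_j^*}{\lambda-\bar z_j}\Big)\bigg].
\]
Its leading term is $(\lambda^{2n},0)$, its second entry is $i\psi_*\lambda^{2n-1}+\cdots$, and $m_j=2iN(z_j)/P'(z_j)$. The polynomial $N_x-U\times N$ has degree at most $2n-1$ and vanishes at the zeros of $P$. So the flow of $H$ is $N_x=U\times N$.

It follows that $N=QM$ embeds $\mathcal T$ as an invariant torus, on which $\psi_*=\Phi$ and the flow is $\theta\mapsto\theta+kx$. We denote its coordinates by $(f^0(\theta),p^0(\theta))$. Since $f^0_j=B(z_j)/(A(z_j)+y(z_j))$ lies in the unit disc, Lemma~\ref{lem:weyl}(a) identifies it with the Weyl function of the wave. The tangent space to phase space at $QM$ is the $4n$-dimensional space
\[
\mathcal V_\theta=\{Z\text{ real}:\ \deg Z\le2n-1,\ \ip{M(z_j)}{Z(z_j)}=0\text{ for all }j\}.
\]
The linearized flow is $Z_x=U\times Z+\delta U\times QM$. At the zeros of $Q$ the last term disappears:
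\begin{equation}\label{eq:Zq}
Z(q_j)_x=U(q_j)\times Z(q_j).
\end{equation}

\begin{lemma}\label{lem:null}
For each $j$ there are a smooth, non-vanishing real null vector $\nu_j(\theta)$ orthogonal to $M(q_j)$ and a smooth function $\gamma_j(\theta)>0$ with the following property. Along the flow $\theta+kx$, the vector $\tau\nu_j$ solves \eqref{eq:Zq} if and only if $\tau_x=-\gamma_j\tau$.
\end{lemma}

\begin{proof}
For $\lambda$ in a gap we have $|B|^2=A^2-R>0$. The real null vectors $(1,e^{i\chi})$ orthogonal to $M(\lambda)$ are given by
\[
e^{i\chi_\pm}=B\,(A\pm i\sqrt{-R})/|B|^2 .
\]
They are distinct, and smooth in $(\theta,\lambda)$. The flow of $m_x=U\times m$ preserves both lines. Thus, for either branch, $a(1,e^{i\chi})$ is a solution with $a>0$, where
\[
a_x=\Re(\Phi e^{-i\chi})a,\qquad \chi_x=\lambda+\Im(\Phi e^{-i\chi}).
\]
Differentiating the second equation in $\lambda$ gives $(a\chi_\lambda)_x=a>0$.

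If $\chi_\lambda$ vanished at a point of the torus, it would be negative on the backward orbit of that point and positive on the forward orbit. This contradicts the recurrence of linear flows on $\T^n$. So $\chi_\lambda$ has one sign on $\T^n$. The function $a|\chi_\lambda|$ is comparable to $a$ and has logarithmic derivative $1/\chi_\lambda$. Hence $a$ grows exponentially if $\chi_\lambda>0$, and decays exponentially if $\chi_\lambda<0$.

The product $a_+a_-(1-\cos(\chi_+-\chi_-))$ of the two solutions is constant, so they cannot both grow. We take the branch with $\chi_\lambda<0$ at $\lambda=q_j$, and set $\gamma_j=1/|\chi_\lambda|$ and $\nu_j=\gamma_j(1,e^{i\chi})$.
\end{proof}

The next result is all that we need from the linear theory.

\begin{proposition}\label{prop:bundle}
Let $\mathcal S_\theta$ be the space of $Z\in\mathcal V_\theta$ such that $Z(q_j)=\tau_j\nu_j(\theta)$ for some $\tau\in\R^n$. Then:
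\begin{itemize}
\item[\textup{(i)}] $\mathcal S_\theta$ is a graph $\delta p=\Lambda(\theta)\delta f$ over all of $\C^n$, with $\Lambda$ real-linear and smooth in $\theta$;
\item[\textup{(ii)}] the vectors in $\mathcal S_\theta$ with $\tau=0$ are exactly the tangent vectors to the torus;
\item[\textup{(iii)}] the linearized flow preserves $\mathcal S$, and $\tau_{j,x}=-\gamma_j\tau_j$;
\item[\textup{(iv)}] $\Omega$ vanishes on $\mathcal S_\theta$, that is, $\Lambda$ is symmetric;
\item[\textup{(v)}] $f^0:\T^n\to\C^n$ is an embedding.
\end{itemize}
\end{proposition}

\begin{proof}
For $Z\in\mathcal S_\theta$, the polynomial $\ip MZ$ has degree at most $3n-1$ and vanishes at all the points $z_j,\bar z_j,q_j$. Hence
\begin{equation}\label{eq:MZ}
\ip MZ\equiv0 .
\end{equation}

(i) Suppose that $Z\in\mathcal S_\theta$ has $\delta f=0$. Then each $Z(z_j)$ is null, so the real polynomial $\ip ZZ$, of degree at most $4n-2$, vanishes at the $2n$ zeros of $P$. On the bands $M$ is timelike, so $\ip ZZ\le0$ there by \eqref{eq:MZ}. Also $\ip ZZ$ vanishes at $q_j$. It therefore has at least two zeros, counted with multiplicity, in each closed gap. This makes $4n$ zeros, so $\ip ZZ\equiv0$. By \eqref{eq:MZ}, $Z$ vanishes on the bands, and so $Z=0$.

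Thus $Z\mapsto\delta f$ is injective. Since $\mathcal S_\theta$ is cut out of $\mathcal V_\theta$ by $2n$ linear conditions, it has dimension exactly $2n$ and the map is bijective. The conditions are smooth in $\theta$ and have constant rank, so $\Lambda$ is smooth.

(ii) We have $\tau=0$ precisely when $Z=QZ_0$ with $\deg Z_0\le n-1$. Now use \eqref{eq:MZ} and Lemma~\ref{lem:torus}.

(iii) This follows from \eqref{eq:Zq} and Lemma~\ref{lem:null}.

(iv) For real polynomial vectors $Y$ and $Z$, the residue theorem gives
\begin{equation}\label{eq:res}
\Re\sum_ji\Big\langle Y(z_j),\frac{2iZ(z_j)}{P'(z_j)}\Big\rangle=-\bigg[\frac{\ip YZ}P\bigg]_{-1}.
\end{equation}
The tangent vector $X_l$ acts by $\delta m_j=Y_l(z_j)\times m_j$. By \eqref{eq:ham}, $\Omega(Z,X_l)$ is the left side of \eqref{eq:res} with $Y=Y_l$. Now $Y_l=\lambda^{l-1}M/y+O(\lambda^{-1})$ and $Z/P=O(\lambda^{-1})$. For $Z\in\mathcal S_\theta$, \eqref{eq:MZ} gives $\ip{Y_l}Z/P=O(\lambda^{-2})$, and so $\Omega(Z,X_l)=0$.

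By (ii) and compactness, it follows that $|\Omega(Z,Z')|\le C|\tau||\tau'|$ on $\mathcal S$. The left side is constant along the linearized flow, and the right side tends to zero by (iii).

(v) By (i) and (ii), $f^0$ is an immersion. Suppose that $M,M'\in\mathcal T$ have the same image. Then $M-M'$ is null at each $z_j$. So $\ip{M-M'}{M-M'}$, of degree at most $2n-2$, vanishes identically. On a band, $A$ and $A'$ have the same sign, so $M+M'$ is timelike. It is orthogonal to the null vector $M-M'$, and hence $M=M'$.
\end{proof}

\section{Whitham modulation theory}\label{sec:whi}

In this section we turn the averaged Lagrangian into a pointwise lower bound for $L$. Along a wave, \eqref{eq:legendre} reads $L=p^0\cdot f^0_x-H$. Whitham's procedure, as used in \cite{CM2020}, replaces the first term by action integrals. This gives the averaged Lagrangian
\begin{equation}\label{eq:avg}
\mathscr L(\theta_x)=W\cdot\theta_x-h,\qquad W_l=\frac1{2\pi}\oint p^0\cdot df^0,
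\end{equation}
where the integral is over the $l$-th cycle of $\T^n$ and $h$ is the value of $H$ on the torus. A perturbed wave does not lie on the torus, so we must extend the action form $p^0\cdot df^0$ to a neighbourhood. Proposition~\ref{prop:bundle} supplies the extension.

On a tubular neighbourhood $\mathcal U$ of $f^0(\T^n)$, let $\pi:\mathcal U\to\T^n$ give the nearest point, and set
\[
\eta=f-f^0(\pi f),\qquad \Delta=|\eta|+|\psi-\Phi(\pi f)| .
\]

\begin{proposition}\label{prop:cal}
If $\mathcal U$ is small enough, there is a smooth closed one-form $\sigma$ on $\mathcal U$, equal to $p^0$ on $f^0(\T^n)$, such that
\[
e(f,\psi):=L(f,\psi)-\sigma(f)\cdot F(f,\psi)+h
\]
satisfies $C^{-1}\Delta^2\le e\le C\Delta^2$ and $|\nabla e|\le C\Delta$ for all $f\in\mathcal U$ and $\psi\in\C$.
\end{proposition}

\begin{proof}
The form $p^0\cdot df^0$ on $\T^n$ is closed, by Proposition~\ref{prop:bundle}(ii) and (iv). With $p^0$ and $\Lambda$ evaluated at $\pi f$, define the closed form
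\[
\sigma_0=\pi^*(p^0\cdot df^0)+d\big(p^0\cdot\eta+\tfrac12\Lambda\eta\cdot\eta\big).
\]
On the torus, $\sigma_0=p^0$. We claim that also $D\sigma_0=\Lambda$ there. Both maps are symmetric. They agree on tangent vectors, as one sees by differentiating $\sigma_0=p^0$ and using Proposition~\ref{prop:bundle}(ii). Their quadratic forms agree on normal vectors, as one sees by restricting $\sigma_0$ to a normal line. This proves the claim.

Next consider $H_0(f)=H(f,\sigma_0(f))$. On the torus, Hamilton's equations give
\[
DH_0=H_f+\Lambda H_p=-p^0_x+\Lambda f^0_x=0 .
\]
In particular $H$ is constant on the torus, so $h$ is well defined. Since $\sigma_0$ is closed, its second derivative is totally symmetric. The contraction of that derivative with $H_p=f^0_x$ is therefore $\Lambda_x$, and
\[
D^2H_0=H_{ff}+H_{fp}\Lambda+\Lambda H_{pf}+\Lambda H_{pp}\Lambda+\Lambda_x .
\]
The vanishing of the right side is the Riccati equation which states that the graph of $\Lambda$ is invariant under the linearized flow. By Proposition~\ref{prop:bundle}(iii), $H_0=h+O(|\eta|^3)$. Writing $\psi_\sharp(f)=\psi_*(f,\sigma_0(f))$, we obtain from \eqref{eq:legendre}
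\begin{equation}\label{eq:semi}
L-\sigma_0\cdot F+h=\tfrac12|\psi-\psi_\sharp|^2+O(|\eta|^3).
\end{equation}

It remains to gain a term comparable to $|\eta|^2$. Let $\mathcal K(\theta):\C^n\to\R^n$ be the map $\delta f\mapsto\tau$ given by Proposition~\ref{prop:bundle}(i), and put $\tau(f)=\mathcal K(\pi f)\eta$. The kernel of $\mathcal K$ is the tangent space of the torus. Hence $|\tau|$ is comparable to $|\eta|$, and $D\tau=\mathcal K$ on the torus.

The vector field $G(f)=F(f,\psi_\sharp(f))=H_p(f,\sigma_0(f))$ is tangent to the torus. Its linearization there is the projection to $\delta f$ of the flow on $\mathcal S$. By Proposition~\ref{prop:bundle}(iii), the function $D\tau_j\,G+\gamma_j(\pi f)\tau_j$ vanishes on the torus together with its differential. Since $F$ is affine in $\psi$,
\[
D\tau_j\,F(f,\psi)=-\gamma_j\tau_j+O(|\eta|^2)+O(|\psi-\psi_\sharp|).
\]
Take $\sigma=\sigma_0+\frac\epsilon2d|\tau|^2$. Then \eqref{eq:semi} gives
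\[
e=\tfrac12|\psi-\psi_\sharp|^2+\epsilon\sum_j\gamma_j\tau_j^2+O(\epsilon|\eta||\psi-\psi_\sharp|)+O(|\eta|^3).
\]
We fix $\epsilon>0$ small and then shrink $\mathcal U$. Since $\psi_\sharp=\Phi(\pi f)+O(|\eta|)$, the two-sided bound follows. Finally, $\nabla e$ is affine in $\psi$ and vanishes where $\Delta=0$, which gives the last estimate.
\end{proof}

\begin{remark}
The form $\sigma$ has periods $2\pi W_l$, so $\sigma=\pi^*(W\cdot d\theta)+dS$ for a function $S$ on $\mathcal U$. With $\theta=\pi f$, we have $e=L-\mathscr L(\theta_x)-\partial_xS$. Thus $e$ is exactly the error made in replacing $L$ by \eqref{eq:avg}.
\end{remark}

\subsection{Whitham theory applied to the perturbed wave}

We now integrate $e$ to obtain a Lyapunov functional. For $\psi\in L^2_{\rm loc}$ and $\theta\in H^1_{\rm loc}(\R;\R^n)$, define
\[
d(\psi;\theta)=\|\psi-\Phi(\theta)\|_{L^2}+\|\theta_x-k\|_{L^2},\qquad d(\psi)=\inf_\theta d(\psi;\theta).
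\]
If the Weyl function $f$ of $\psi$ takes values in $\mathcal U$, we let $\theta^\psi:\R\to\R^n$ be a lift of $\pi f$ and put
\[
\mathcal E[\psi]=\int_\R e(f,\psi)\,dx .
\]

\begin{lemma}\label{lem:comp}
If $d(\psi;\theta)$ is small enough, then $f$ takes values in $\mathcal U$, and for a suitable lift
\[
\|f-f^0(\theta)\|_{L^2\cap L^\infty}+\|\theta^\psi-\theta\|_{L^2\cap L^\infty}\le Cd(\psi;\theta).
\]
Moreover,
\[
C^{-1}d(\psi;\theta^\psi)^2\le\mathcal E[\psi]\le Cd(\psi)^2 .
\]
\end{lemma}

\begin{proof}
The function $\tilde f=f^0(\theta(x))$ satisfies $\tilde f_x=F(\tilde f,\psi)+w$, where $|w|\le C(|\theta_x-k|+|\psi-\Phi(\theta)|)$. Lemma~\ref{lem:weyl}(a), with $K_0=\max|\Phi|+1$, gives the bound on $f-\tilde f$. The bound on $\theta^\psi-\theta$ follows because $\pi$ is Lipschitz. Hence $\|\Delta\|_{L^2}\le Cd(\psi;\theta)$. Taking the infimum over $\theta$ gives the upper bound on $\mathcal E$.

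For the lower bound, $\theta^\psi_x=D\pi(f)F(f,\psi)$. This expression is affine in $\psi$ and equals $k$ where $\Delta=0$. So $|\theta^\psi_x-k|\le C\Delta$, and Proposition~\ref{prop:cal} applies.
\end{proof}

Let $\bar\theta$ denote the convolution of $\theta$ with a fixed even mollifier. For every $s$,
\begin{equation}\label{eq:moll}
\|\bar\theta-\theta\|_{L^2\cap L^\infty}+\|\bar\theta_x-k\|_{H^s}\le C_s\|\theta_x-k\|_{L^2}.
\end{equation}

\begin{lemma}\label{lem:cons}
If $d(\psi_0;\theta)$ is small enough, then \eqref{eq:nls} has a solution $\psi=\Phi(\bar\theta+\omega t)+v$ on $|t|\le1$ with $\psi(0)=\psi_0$, such that $v\in C_tL^2_x$ and
\[
\|v\|_{L^\infty_tL^2_x\cap L^4_tL^\infty_x}\le Cd(\psi_0;\theta).
\]
Along this solution, $\mathcal E[\psi(t)]$ is constant.
\end{lemma}

\begin{proof}
The solution is constructed in Appendix~\ref{app:cauchy}. By \eqref{eq:moll}, Lemma~\ref{lem:comp} applies to it with the phases $\bar\theta+\omega t$.

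Suppose first that $v(0)\in H^\infty$. Then $\psi$ is smooth with bounded derivatives, and $f_{j,t}=\rho_{V(z_j)}(f_j)$ by Lemma~\ref{lem:weyl}(b). Direct differentiation gives
\[
\partial_t\big(\tfrac12|\psi|^2\big)=\partial_x\Im(\bar\psi\psi_x),\qquad
\partial_t(\bar\psi f_j)=-i\partial_x(\alpha_j-\tilde\beta_jf_j),
\]
where $V(z_j)=(\alpha_j,\beta_j,\tilde\beta_j)$. Since $\sigma$ is closed, $\partial_t(\sigma\cdot f_x)=\partial_x(\sigma\cdot f_t)$. Therefore $e_t+J_x=0$, where
\[
J=\sigma(f)\cdot f_t+\Re\sum_jic_j(\alpha_j-\tilde\beta_jf_j)-\Im(\bar\psi\psi_x)
\]
is a continuous function of $(f,\psi,\psi_x)$.

We claim that $J$ is constant on the torus. There $\sigma=p^0$, so \eqref{eq:ham} and \eqref{eq:res} give
\[
J=-\Big[\frac{Qy}P\,\ip V{M/y}\Big]_{-1}-\Im(\bar\Phi\Phi_x).
\]
By \eqref{eq:expand}, $\ip V{M/y}=\lambda^2-\Im(\bar\Phi\Phi_x)\lambda^{-1}+O(\lambda^{-2})$. The series $Qy/P=1+O(\lambda^{-1})$ has constant coefficients. The two terms involving $\Phi$ cancel, which proves the claim.

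As $x\to\pm\infty$, the triple $(f,\psi,\psi_x)$ approaches its torus value at $\bar\theta+\omega t$. For $f$ this follows from Lemma~\ref{lem:weyl}(a). So $J$ is bounded and has the same limit at both ends. Integrating $e_t+J_x=0$ over large rectangles shows that $\mathcal E$ is constant.

For general $v(0)$ we approximate in $L^2$. The solutions converge in $C_tL^2_x$, and their Weyl functions converge in $L^2\cap L^\infty$ by Lemma~\ref{lem:weyl}(a). The bound $|\nabla e|\le C\Delta$ then shows that $\mathcal E$ converges.
\end{proof}

We can now state the first main result.

\begin{theorem}\label{th:one}
For every isospectral torus $\mathcal T$, with any number $n\geq1$ of gaps, there are $\epsilon_0,C>0$ with the following property. If $d(\psi_0)\le\epsilon_0$, then \eqref{eq:nls} has a global solution $\psi$ with $\psi(0)=\psi_0$, and there is a continuous $\theta:\R^2\to\R^n$ such that, for all $t\in\R$,
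\begin{equation}\label{eq:main}
\|\psi(t)-\Phi(\theta(t))\|_{L^2}+\|\theta_x(t)-k\|_{L^2}+\frac{\|\theta(t)-\theta(0)-\omega t\|_{L^2}}{1+|t|}\le Cd(\psi_0).
\end{equation}
The solution is unique among those in $L^4_{\rm loc}(\R;L^\infty)$ with $\psi-\Phi(\theta(0)+\omega t)\in C(\R;L^2)$.

In particular, this applies to $\psi_0=\Phi(\theta_*+kx)+v_0$ whenever $\|v_0\|_{L^2}\le\epsilon_0$. In that case $d(\psi_0)\le\|v_0\|_{L^2}$ and $\|\theta(0)-\theta_*-kx\|_{L^2}\le C\|v_0\|_{L^2}$.
\end{theorem}

\begin{proof}
We treat $t\ge0$, the other direction being identical. Suppose that the solution has been constructed up to an integer time $j$, with $d(\psi(j))$ small and $\mathcal E[\psi(j)]=\mathcal E[\psi_0]$. By Lemma~\ref{lem:comp},
\[
d(\psi(j);\theta^{\psi(j)})\le C\mathcal E[\psi_0]^{1/2}\le C'd(\psi_0),
\]
where $C'$ does not depend on $j$. If $\epsilon_0$ is small, Lemma~\ref{lem:cons} extends the solution to time $j+1$, with the same value of $\mathcal E$ and with $d(\psi(t))\le C''d(\psi_0)$. By induction the solution is global.

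The Weyl function is continuous in $(x,t)$ by Lemma~\ref{lem:weyl}(a). Let $\theta$ be a continuous lift of $\pi f$. The first two terms of \eqref{eq:main} are bounded by $C\mathcal E[\psi_0]^{1/2}$. For $j\le t\le j+1$, Lemmas~\ref{lem:comp} and \ref{lem:cons} and \eqref{eq:moll} give
\[
\|\theta(t)-\theta(j)-\omega(t-j)\|_{L^2}\le Cd(\psi_0).
\]
Summing over $j$ bounds the third term, and shows that $\psi$ lies in the stated class. Uniqueness is proved in Appendix~\ref{app:cauchy}. The last assertion follows from Lemma~\ref{lem:comp} with the phases $\theta_*+kx$.
\end{proof}

\begin{corollary}\label{cor:tw}
Let $\varphi(x,t)=e^{i\omega_0t}\phi(x+ct)$ be a travelling wave of \eqref{eq:nls} with periodic, non-constant modulus. If $\|v_0\|_{L^2}$ is small enough, then the solution with datum $\varphi(\cdot,0)+v_0$ is global, and there are real functions $\alpha(x,t)$ and $\xi(x,t)$ such that
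\[
\sup_{t\in\R}\Big(\|\psi(t)-e^{i\alpha}\varphi(\cdot+\xi,t)\|_{L^2}+\|\alpha_x(t)\|_{L^2}+\|\xi_x(t)\|_{L^2}\Big)\le C\|v_0\|_{L^2}.
\]
\end{corollary}

\begin{proof}
The statement is invariant under Galilean boosts, so we may take $c=0$. Appendix~\ref{app:tw} shows that $\varphi$ is then a two-gap solution. The fields $X_1$ and $X_2$ generate phase rotation and translation, and they span the tangent space. We take for $\alpha$ and $\xi$ the components of $\theta-\theta_*-kx-\omega t$ in this basis.
\end{proof}

\begin{remark}
Theorem~\ref{th:one} also allows initial phases which deviate from a linear function by an unbounded amount, since only $\theta_x-k$ has to be small. By \eqref{eq:main}, on any interval of length $\ell\ge1$ the solution is within $C\ell\,d(\psi_0)$ in $L^2$ of a single unmodulated wave.
\end{remark}

\section{Waves with infinitely many gaps}\label{sec:inf}

The constants in Theorem~\ref{th:one} depend on the torus, so we cannot simply let $n\to\infty$. In this section we work instead with the Weyl functions $f(\lambda,x)$ and $g(\lambda,x)$ on the whole upper half-plane. For real $\lambda$, the same letters denote their boundary values. These exist and satisfy $fg\ne1$ almost everywhere.

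\begin{definition}
Let $\Sigma\subset\R$ be closed. We write $\mathcal R(\Sigma)$ for the set of bounded potentials $\psi$ such that $\mathcal D_\psi$ has spectrum in $\Sigma$ and is reflectionless there, that is, $g=\bar f$ almost everywhere on $\Sigma$.
\end{definition}

The departure from this condition is measured by
\[
r_\psi(\lambda)=\frac{|f-\bar g|}{|1-fg|}\in[0,1],\qquad\lambda\in\R .
\]
For real $\lambda$, the evolutions in $x$ and $t$ move $f$ and $\bar g$ by the same element of $SU(1,1)$, and $r_\psi$ is invariant under such maps. Hence $r_\psi$ does not depend on $x$. By Lemma~\ref{lem:weyl}(b) it is conserved along smooth solutions with bounded derivatives.

We first show that $r_\psi$ controls $\psi$ pointwise. Put
\begin{equation}\label{eq:m}
(a,b,\tilde b)=\frac{(1+fg,\,2f,\,2g)}{1-fg},\qquad
D_\zeta=a-\tfrac12(\bar\zeta b+\zeta\tilde b)=\frac{(1-\bar\zeta f)(1-\zeta g)}{1-fg},
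\end{equation}
where $|\zeta|=1$.

\begin{lemma}\label{lem:trace}
Let $\psi$ be bounded and continuous. Then $\Re D_\zeta>0$ in the upper half-plane, and $|\arg D_\zeta|\le\frac\pi2r_\psi$ almost everywhere on $\R$. If $r_\psi\in L^1(\R)$, then $|\psi(x)|\le\frac12\int r_\psi$, and for all $K>0$
\begin{equation}\label{eq:trace}
\big|\Im(\bar\zeta\psi(x))+K\arg D_\zeta(iK,x)\big|\le\frac12\int_\R\frac{s^2}{s^2+K^2}\,r_\psi(s)\,ds .
\end{equation}
\end{lemma}

\begin{proof}
The numbers $w_1=(1+\bar\zeta f)/(1-\bar\zeta f)$ and $w_2=(1+\bar\zeta\bar g)/(1-\bar\zeta\bar g)$ lie in the right half-plane, and $2/D_\zeta=w_1+\bar w_2$. On the real line,
\[
|\sin\arg D_\zeta|=\frac{|\Im(w_1-w_2)|}{|w_1+\bar w_2|}\le\frac{|w_1-w_2|}{|w_1+\bar w_2|}=r_\psi .
\]
This proves the first assertion. At $\lambda=iK$ the Riccati equation reads
\[
f(x)=\frac12\int_{-\infty}^xe^{-K(x-s)}(\psi-\bar\psi f^2)\,ds,
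\]
and there is a similar formula for $g$. Hence $|f|,|g|\le\|\psi\|_\infty/K$, while $2Kf\to\psi(x)$ and $2Kg\to-\bar\psi(x)$ as $K\to\infty$. It follows that $K\arg D_\zeta(iK,x)\to-\Im(\bar\zeta\psi(x))$. On the other hand, the Poisson formula for the bounded harmonic function $\arg D_\zeta$ gives
\[
K\arg D_\zeta(iK,x)=\frac1\pi\int_\R\frac{K^2}{s^2+K^2}\arg D_\zeta(s,x)\,ds .
\]
So $\Im(\bar\zeta\psi(x))=-\frac1\pi\int\arg D_\zeta(s,x)\,ds$, and both estimates follow.
\end{proof}

Next we bound $r_\psi$ at the initial time.

\begin{lemma}\label{lem:refl}
Suppose that $|\R\setminus\Sigma|<\infty$ and $\phi\in\mathcal R(\Sigma)$. There is a constant $C$ such that
\[
\int_\Sigma r_{\phi+v}\,d\lambda\le C\|v\|_{W^{2,1}}
\]
for all $v\in C_c^\infty(\R)$ with $\|v\|_{W^{2,1}}\le1$.
\end{lemma}

\begin{proof}
Let $m^0=(a,b,\tilde b)$ be the vector \eqref{eq:m} for $\phi$. For almost every $\lambda\in\Sigma$ it is real, lies on the hyperboloid $a=\sqrt{1+|b|^2}$, and solves $m_x=U_\phi\times m$.

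The function $a$ has positive real part in the upper half-plane, and $a(iK,x)=1+O(K^{-2})$. Its Herglotz representation gives
\[
\frac1\pi\int_\Sigma\frac{K\,a(s,x)}{s^2+K^2}\,ds\le1+O(K^{-2}).
\]
We subtract the total mass of the Poisson kernel, multiply by $\pi K$ and let $K\to\infty$. Since $a\geq1$ on $\Sigma$, monotone convergence yields
\begin{equation}\label{eq:abound}
\int_\Sigma\big(a(\lambda,x)-1\big)\,d\lambda\le|\R\setminus\Sigma|\qquad\text{for every }x .
\end{equation}

Let $\psi=\phi+v$, and let $m$ solve $m_x=U_\psi\times m$ with $m=m^0$ to the left of the support of $v$. The potentials $\psi$ and $\phi$ have the same $f$ to the left of the support, and the same $g$ to the right. At a point $X$ to the right, $m$ and $m^0$ are therefore the points of the hyperboloid corresponding to the values $f$ and $\bar g$ for $\psi$. Thus $r_\psi=\tanh(\delta/2)\le\delta$, where $\delta$ is the hyperbolic distance between $m(X)$ and $m^0(X)$.

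Let $m^1=(a^1,b^1)$ be any path on the hyperboloid which equals $m^0$ outside the support of $v$ and solves $m^1_x=(U_\psi+Y)\times m^1$ for some real $Y=(\alpha,\beta)$. The flow of $U_\psi$ is isometric. The length of a tangent vector is at most the modulus of its second entry. Hence
\begin{equation}\label{eq:dist}
r_\psi\le\int_\R\big(|\alpha||b^1|+|\beta|a^1\big)\,dx .
\end{equation}
For $|\lambda|\le1$ we take $m^1=m^0$, which gives $r_\psi\le\int|v|a\,dx$.

For $|\lambda|>1$ we take $m^1=\exp(w\times)\,m^0$, with $w=(0,-v/\lambda+iv_x/\lambda^2)$. Then $a^1\le Ca$ and $|b^1|\le|b|+Ca/|\lambda|$. The calculation in Appendix~\ref{app:gauge} shows that
\begin{equation}\label{eq:gauge}
Y=\frac1\lambda\Big(\tfrac12|v|^2+\Re(v\bar\phi),\,0\Big)+O\Big(\frac{|v|+|v_x|+|v_{xx}|}{\lambda^2}\Big).
\end{equation}
By \eqref{eq:dist},
\[
r_\psi\le C\int_\R\big(|v|+|v_x|+|v_{xx}|\big)\Big(\frac{|b|}{|\lambda|}+\frac a{\lambda^2}\Big)dx .
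\]
Now $|b|\le(a-1)+\sqrt{2(a-1)}$. By \eqref{eq:abound} and the Cauchy--Schwarz inequality, the integral of $|b|/|\lambda|+a/\lambda^2$ over $\Sigma\cap\{|\lambda|>1\}$ is bounded uniformly in $x$. So is the integral of $a$ over $\Sigma\cap[-1,1]$. Integrating first in $\lambda$ proves the lemma.
\end{proof}

These two lemmas give the second main result.

\begin{theorem}\label{th:two}
Let $\Sigma\subset\R$ be closed with $|\R\setminus\Sigma|<\infty$. Let $\varphi$ be a smooth global solution of \eqref{eq:nls} with $\varphi(\cdot,0)\in\mathcal R(\Sigma)$, and suppose that $\varphi$ and its derivatives are bounded on bounded time intervals. If $\|v_0\|_{W^{2,1}}\le1$, then the solution $\psi\in\varphi+C_tH^1_x$ with datum $\varphi(\cdot,0)+v_0$ is global, and
\begin{equation}\label{eq:sup}
\sup_{x,t}|\psi(x,t)|\le\tfrac12|\R\setminus\Sigma|+C\|v_0\|_{W^{2,1}} .
\end{equation}
Moreover, for all $\epsilon,\ell>0$ there is $\delta>0$ such that $\|v_0\|_{W^{2,1}}\le\delta$ implies
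\begin{equation}\label{eq:stab}
\sup_{x_0,t\in\R}\ \inf_{\chi\in\mathcal R(\Sigma)}\ \sup_{|x-x_0|\le\ell}|\psi(x,t)-\chi(x)|\le\epsilon .
\end{equation}
\end{theorem}

\begin{proof}
Let $v_0\in C_c^\infty$. The local solution is smooth with bounded derivatives, so $r_\psi$ is conserved. Lemmas~\ref{lem:trace} and \ref{lem:refl}, with $r_\psi\le1$ off $\Sigma$, give \eqref{eq:sup}. The solution is then global by Appendix~\ref{app:cauchy}. Since $C_c^\infty$ is dense in $W^{2,1}\subset H^1$, continuous dependence extends these conclusions to all $v_0$. It also reduces \eqref{eq:stab} to the case $v_0\in C_c^\infty$.

Suppose that \eqref{eq:stab} fails. The set $\mathcal R(\Sigma)$ is invariant under translation. So there are perturbations $v_j\to0$ in $W^{2,1}$, and translates $\psi_j$ of the corresponding solutions at certain times, whose uniform distance from $\mathcal R(\Sigma)$ on $[-\ell,\ell]$ exceeds $\epsilon$. The $\psi_j$ are uniformly bounded, and $\int_\Sigma r_{\psi_j}\to0$.

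For fixed large $K$, the Riccati equations show that the functions $x\mapsto K\arg D^j_\zeta(iK,x)$ are uniformly Lipschitz. The right side of \eqref{eq:trace} is at most
\[
\frac12\int_\Sigma r_{\psi_j}+\frac12\int_{\R\setminus\Sigma}\frac{s^2}{s^2+K^2}\,ds,
\]
which is small when $j$ and $K$ are large. Taking $\zeta=1$ and $\zeta=i$, we see that the $\psi_j$ are equicontinuous. A subsequence converges locally uniformly to a bounded function $\chi$. We claim that $\chi\in\mathcal R(\Sigma)$, which is a contradiction.

Let $\lambda\in\R\setminus\Sigma$. By Lemma~\ref{lem:weyl}(b), for every test function $u$,
\[
\|(\mathcal D_{\psi_j}-\lambda)u\|_{L^2}\ge\big(\operatorname{dist}(\lambda,\Sigma)-\|v_j\|_\infty\big)\|u\|_{L^2}.
\]
Passing to the limit shows that $\lambda$ is not in the spectrum of $\mathcal D_\chi$.

By Lemma~\ref{lem:weyl}(a), the Weyl functions of $\psi_j$ converge to those of $\chi$ when $\Im\lambda$ is large. By Vitali's theorem they converge throughout the upper half-plane. The bounded harmonic functions $\arg D^j_\zeta(\cdot,0)$ therefore converge, and their boundary values converge weak-$*$ in $L^\infty(\R)$. Since
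\[
\int_\Sigma|\arg D^j_\zeta|\le\frac\pi2\int_\Sigma r_{\psi_j}\to0,
\]
the function $D_\zeta$ for $\chi$ is real almost everywhere on $\Sigma$. Using $\zeta=\pm1,\pm i$ in \eqref{eq:m}, we find that $a$ is real and $\tilde b=\bar b$. As $f=b/(1+a)$ and $g=\tilde b/(1+a)$, this means that $g=\bar f$.
\end{proof}

\begin{corollary}
Every smooth spatially periodic solution of \eqref{eq:nls} is stable in the sense of \eqref{eq:sup} and \eqref{eq:stab}, with $\Sigma$ the spectrum of its Dirac operator.
\end{corollary}

\begin{proof}
Smooth periodic data give smooth global solutions. A periodic potential is reflectionless on its spectrum by Floquet theory, and the gap lengths of a smooth one are summable \cite{GK2014}.
\end{proof}

\begin{remark}
In the periodic case, $\mathcal R(\Sigma)$ is the usual isospectral torus, with one circle of Dirichlet data for each open gap. For this description, and for reflectionless almost periodic solutions with Cantor spectrum, see \cite{GK2014,FLLZ2025}. The proof of Theorem~\ref{th:two} does not use any parametrization of $\mathcal R(\Sigma)$.
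\end{remark}

\section{Discussion and open problems}\label{sec:dis}

We have shown that the finite-gap solutions of \eqref{eq:nls} are nonlinearly stable in $L^2(\R)$ up to phase modulation, and that stability under localized perturbations persists when there are infinitely many gaps. For the defocusing cubic equation, this upgrades the necessary condition studied in \cite{CM2020} to a nonlinear statement valid for all time. Proposition~\ref{prop:cal} uses only the properties listed in Proposition~\ref{prop:bundle} and the form \eqref{eq:legendre} of the Legendre transform. It may therefore be useful for other equations.

Both theorems rely on integrability, and we claim nothing for the general nonlinearities of \cite{CM2020,LBJM2019}. For those equations we know of no conserved density that can take the place of \eqref{eq:L}.

Theorem~\ref{th:two} asks more of the perturbation than Theorem~\ref{th:one}, and its conclusion is only qualitative. We do not know whether every smooth periodic solution is stable under perturbations that are small merely in $L^2(\R)$. A proof along the lines of Section~\ref{sec:whi} would need infinitely many points $z_j$, with estimates that remain uniform as the gaps close.

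Finally, \eqref{eq:main} bounds the phases but does not describe their motion. We expect that, for large times, the modulation is carried along the $2n$ characteristics of the Whitham system. Proving this for perturbations in $L^2(\R)$ remains open.

\appendix

\section{The isospectral torus}\label{app:torus}

Here we prove Lemma~\ref{lem:torus}. Define real polynomials by $D=A-\Re B$, $D^\sharp=A+\Re B$ and $\Gamma=\Im B$ for real $\lambda$. Then $\ip MM=R$ becomes $DD^\sharp-\Gamma^2=R$. On the bands, $D$ has the sign of $A$. So $D$ has exactly one zero $\mu_j$ in each closed gap, and $(\mu_j,\Gamma(\mu_j))$ lies on the oval $\Gamma^2=-R(\mu)$ over that gap. Conversely, a point on each oval determines $D$, then $\Gamma$ by interpolation, and then $D^\sharp=(R+\Gamma^2)/D$. The resulting $M$ lies in $\mathcal T$. Thus $\mathcal T$ is homeomorphic to a product of $n$ circles.

The linearization of $\ip MM$ is $D^\sharp\delta D+D\,\delta D^\sharp-2\Gamma\delta\Gamma$, where the variations have degree at most $n-1$. Since $R$ has simple zeros, $D^\sharp$ and $\Gamma$ do not both vanish at any $\mu_j$. Given a polynomial of degree at most $2n-1$, we can therefore choose $\delta D$ and $\delta\Gamma$ to match its values at the $\mu_j$, and then solve for $\delta D^\sharp$. So the linearization is surjective. The sign condition on $A$ is open in the level set, and hence $\mathcal T$ is a manifold with the stated tangent space.

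Write $\lambda^{l-1}M/y=Y_l+Y_l^-$. Then $Y_l\times M=-Y_l^-\times M$ has degree at most $n-1$ and is orthogonal to $M$, so it is tangent. Taking the polynomial part of $(Y_i+Y_i^-)\times(Y_l+Y_l^-)=0$ gives $X_iY_l-X_lY_i=Y_i\times Y_l$. The Jacobi identity then shows that $X_i$ and $X_l$ commute.

Finally, suppose that $Y\times M=0$, where $Y$ is a linear combination of $Y_1,\dots,Y_n$. The vector $M(\lambda)$ never vanishes, because $R$ has simple zeros. So $Y$ is a polynomial multiple of $M$. Since $\deg Y<n$, we have $Y=0$. The leading term of $Y_l$ is $(\lambda^{l-1},0)$, so the combination is trivial.

\section{The Cauchy problem}\label{app:cauchy}

We use the standard argument of \cite{Tsutsumi1987}. Let $\mathcal N(\psi)=\frac12|\psi|^2\psi$, and let $\varphi$ be smooth with bounded derivatives. Then $\psi=\varphi+v$ solves \eqref{eq:nls} if
\[
iv_t-v_{xx}=\mathcal N(\varphi)-\mathcal N(\varphi+v)-\mathcal Z,\qquad \mathcal Z=i\varphi_t-\varphi_{xx}+\mathcal N(\varphi).
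\]
In Lemma~\ref{lem:cons} we have $\varphi=\Phi(\bar\theta+\omega t)$. Then \eqref{eq:moll} gives $\|\mathcal Z\|_{H^s}\le C_sd(\psi_0;\theta)$ and $\|v(0)\|_{L^2}\le Cd(\psi_0;\theta)$.

The Strichartz estimate bounds the norm of $v$ in $L^\infty L^2\cap L^4L^\infty$ by $\|v(0)\|_{L^2}$ and the $L^1L^2$ norm of the right side. On a time interval of length $t_0\le1$,
\[
\|\mathcal N(\varphi+v)-\mathcal N(\varphi+v')\|_{L^1L^2}\le Ct_0^{1/2}\big(\|\varphi\|_\infty+\|v\|_{L^4L^\infty}+\|v'\|_{L^4L^\infty}\big)^2\|v-v'\|_{L^\infty L^2}.
\]
The contraction principle on a fixed number of short intervals gives the solution for $|t|\le1$, its bound, and Lipschitz dependence on $v(0)$. The same inequality gives uniqueness in the class of Theorem~\ref{th:one}.

For integers $s\ge1$, we have
\[
\|\mathcal N(\varphi+v)-\mathcal N(\varphi)\|_{H^s}\le C_s(1+\|v\|_\infty)^2\|v\|_{H^s}.
\]
By Gr\"onwall's inequality, $H^s$ regularity persists as long as $v\in L^2_tL^\infty_x$. In Theorem~\ref{th:two} we have $\mathcal Z=0$. The problem is then locally well posed in the algebra $H^1$, and the last estimate shows that a solution continues as long as it stays bounded.

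\section{The travelling waves as two-gap solutions}\label{app:tw}

With $c=0$, the profile solves $\phi''+\omega_0\phi-\frac12|\phi|^2\phi=0$. It has the first integrals
\[
\kappa=\Im(\bar\phi\phi'),\qquad 2E=|\phi'|^2+\omega_0|\phi|^2-\tfrac14|\phi|^4 .
\]
The vector $M=V-(\omega_0,0)$, with $\psi=\phi$, satisfies $M_x=U\times M$ and
\[
\ip MM=\lambda^4-2\omega_0\lambda^2-2\kappa\lambda+\omega_0^2-2E=:R .
\]
The function $s=|\phi|^2$ satisfies $(s')^2=s^3-4\omega_0s^2+8Es-4\kappa^2$. As $s$ is periodic and non-constant, this cubic has roots $0\le s_1<s_2<s_3$, and $s_1\le s\le s_2$.

The cubic is the resolvent of the quartic $R$. Choose $r_i$ with $r_i^2=s_i$, $r_2,r_3>0$ and $r_1r_2r_3=2\kappa$. The zeros of $R$ are
\[
\tfrac12(r_1-r_2-r_3)<\tfrac12(r_2-r_1-r_3)<\tfrac12(r_3-r_1-r_2)<\tfrac12(r_1+r_2+r_3).
\]
At the midpoint $-r_1/2$ of the middle band, $A=\frac14(2s-s_2-s_3)<0$. Hence $M\in\mathcal T$ with $n=2$. Finally, $V\times M=\omega_0(1,0)\times M$, so the time flow on the torus is rotation by $e^{i\omega_0t}$.

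\section{The gauge transformation}\label{app:gauge}

Here we verify \eqref{eq:gauge}. If $m^1=\exp(w\times)m^0$, then
\[
U_\psi+Y=\exp(w\times)U_\phi+\int_0^1\exp(sw\times)w_x\,ds .
\]
Recall that $|\lambda|>1$ and $|v|,|v_x|\le1$. Modulo terms of size $\lambda^{-2}(|v|+|v_x|+|v_{xx}|)$, we have
\begin{align*}
w\times U_\phi&=\big(\lambda^{-1}\Re(v\bar\phi),\ iv+\lambda^{-1}v_x\big),\\
\tfrac12w\times(w\times U_\phi)&=\big(\tfrac12\lambda^{-1}|v|^2,\ 0\big),\\
w_x&=\big(0,\ -\lambda^{-1}v_x\big),
\end{align*}
and all the remaining terms of the two series are of that size. Adding these to $U_\phi$ and subtracting $U_\psi=U_\phi+(0,iv)$ gives \eqref{eq:gauge}.

\end{document}
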